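\documentclass[11pt,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\bb}[1]{\mathbb{#1}}
\newcommand{\mf}[1]{\mathfrak{#1}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\dv}{div}

\begin{document}

\title[Positivity in $K$-theory for solvable group actions]{Positivity in $T$-Equivariant $K$-theory of varieties with a solvable group action}
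\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\noindent
{\bf Abstract:} We prove a positivity theorem in the torus-equivariant Grothendieck group of a complex variety acted on by a connected solvable group. It expresses the canonical sheaf of a subvariety as a positive combination of sheaves attached to invariant subvarieties, and it is the $K$-theoretic counterpart of the theorems of Hirschowitz, Kumar-Nori and Graham on cycles. The variety need not be homogeneous, smooth or complete. This extends $K$-theoretic positivity from flag varieties to all quasi-projective spherical varieties. The sign-alternation theorem of Compton-Kumar follows in a few lines, for every Kac-Moody group and every parabolic subgroup.

\section{Introduction}

Let $B=T\ltimes U$ be a connected solvable linear algebraic group over $\bb{C}$, with maximal torus $T$ and unipotent radical $U$. Let $\beta_1,\dots,\beta_n$ be the weights of $T$ on $\Lie U$, listed with multiplicity. Let $X$ be a $B$-variety which is a closed $B$-stable subvariety of some smooth $B$-variety; every normal quasi-projective $B$-variety is of this kind. Write $K_0^T(X)$ for the Grothendieck group of $T$-equivariant coherent sheaves on $X$, a module over the representation ring $R(T)$. For an irreducible closed subvariety $Y\subset X$ with a desingularization $\pi:\widetilde{Y}\to Y$, let
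\[\cK_Y:=\pi_*\omega_{\widetilde{Y}}\]
be the Grauert-Riemenschneider sheaf. If $Y$ has rational singularities, this is its dualizing sheaf.

Suppose that $Z\subset X$ is the closure of a $B$-orbit $O$. Let $\Lambda(Z)$ be the lattice of weights $\lambda$ of the $B$-eigenfunctions $f_\lambda$ on $O$. Choose a $B$-equivariant desingularization $\pi:\widetilde{Z}\to Z$ in which the complement of $O$ is a simple normal crossing divisor. For $\lambda\in\Lambda(Z)_{\bb{Q}}$ we have the $\bb{Q}$-divisor $\dv f_\lambda$ on $\widetilde{Z}$, and we put
\[\cK_{Z,\lambda}:=\pi_*\omega_{\widetilde{Z}}(\lceil \dv f_\lambda\rceil).\]
This is a $T$-stable sheaf of rational top forms, and $\cK_{Z,0}=\cK_Z$. Finally, for $J\subset\{1,\dots,n\}$, put
\[x_J:=\prod_{j\in J}(e^{\beta_j}-1)\in R(T),\qquad \Pi_J:=\Big\{\sum_{j\notin J}c_j\beta_j:\ c_j\in\bb{Q},\ 0\leq c_j<1\Big\}.\]

Our main result, Theorem \ref{main}, makes no assumption on the orbits of $B$. When there are finitely many of them, for instance when $X$ is a spherical variety and $B$ is a Borel subgroup, it reads as follows.

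\begin{theorem}\label{thm:sph} Assume that $B$ has finitely many orbits on $X$, and let $Y\subset X$ be an irreducible closed subvariety.
\begin{enumerate}
\item[(a)] If $Y$ is $T$-stable, then $[\cK_Y]\in K_0^T(X)$ is a finite sum of classes
\[x_J\,e^{\mu}\,[\cK_{Z,\lambda}],\]
where $Z$ is a $B$-orbit closure, $\lambda\in\Lambda(Z)_\bb{Q}$, $J\subset\{1,\dots,n\}$, and $\mu$ is a character of $T$ with $\mu-\lambda\in\Pi_J$.
\item[(b)] For arbitrary $Y$, the class $[\cK_Y]\in K_0(X)$ is a finite sum of classes $[\cK_{Z,\lambda}]$.
\end{enumerate}
\end{theorem}

If $U$ already has finitely many orbits, then all the lattices $\Lambda(Z)$ vanish, and duality turns Theorem \ref{thm:sph} into a sign rule.

\begin{theorem}\label{thm:sign} Assume that $U$ has finitely many orbits on $X$, that their closures $Z$ have rational singularities, and that all the $\beta_j$ are nonnegative combinations of a basis $\alpha_1,\dots,\alpha_r$ of the character lattice of $T$. Then, for every $T$-stable irreducible closed subvariety $Y\subset X$ with rational singularities, $[\cO_Y]=\sum_Z d_Z[\cO_Z]$ with
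\[(-1)^{\dim Y-\dim Z}\,d_Z\in\bb{Z}_{\geq 0}[(e^{-\alpha_1}-1),\dots,(e^{-\alpha_r}-1)].\]
\end{theorem}

For cycles, results of this generality are classical. Hirschowitz \cite{Hi} and Fulton-MacPherson-Sottile-Sturmfels \cite{FMSS} moved effective cycles to invariant ones. Kumar-Nori \cite{KN} used unipotent actions with finitely many orbits to prove positivity of the cup product on Kac-Moody flag varieties, and Graham \cite{Gr} proved the equivariant statement for all solvable actions (see also \cite{Br1}).

In $K$-theory, sign-alternation on a finite-dimensional $G/P$ is due to Brion \cite{Br2}. Its equivariant form was conjectured by Graham-Kumar \cite{GK} and proved by Anderson-Griffeth-Miller \cite{AGM}. For symmetrizable Kac-Moody groups, the structure constants were treated by Kumar \cite{Ku}, Baldwin-Kumar \cite{BaKu} and Compton-Kumar \cite{CK}; for quantum $K$-theory, see Buch-Chaput-Mihalcea-Perrin \cite{BCMP}. These proofs write a coefficient as an Euler characteristic by means of a dual basis, move the factors into general position, and apply a vanishing theorem of Kawamata-Viehweg type. A general $B$-variety has neither such a dual basis nor enough automorphisms for general position.

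We give three applications. First, Theorem \ref{thm:sign}, applied to the diagonal of a Schubert variety, gives the main theorem of \cite{CK}, without symmetrizability and without the finite type condition on the parabolic subgroup (Corollary \ref{cor:KM}). Second, on a projective spherical variety, the classes of $K^0(X)$ which are nonnegative on the finitely many classes $[\cK_{Z,\lambda}]$ are closed under multiplication (Corollary \ref{cor:ring}). On $G/P$ this is precisely the sign-alternation of the nonequivariant structure constants in the basis dual to the Schubert structure sheaves. Third, we show in an appendix that the adjoint Hilbert function of any subvariety of a projective toric variety counts lattice points in translates of open faces.

We return to the method used for cycles: we move along one additive subgroup at a time, in a family over $\bb{P}^1$. The flat limit of a structure sheaf may have nilpotents and embedded components, and it does not stay in any class of sheaves with controlled signs. We take limits instead of the lowest pieces of the Hodge filtration of mixed Hodge modules, which go back to Koll\'ar \cite{Ko} and Saito \cite{S3}. Both the limit at infinity and the sweep of the family are again built from such sheaves. This gives the subtraction-free recursion of Proposition \ref{prop:step}. The use of nearby cycles to produce $U$-equivariant sheaves has a precedent in the geometric Jacquet functor of Emerton-Nadler-Vilonen \cite{ENV}.

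The expansions in Theorem \ref{thm:sph} need not be unique, and the proof does not give a combinatorial rule for them. We do not know whether the terms with $\lambda\neq 0$ can always be avoided.

\section{Notation}\label{notation}

All varieties are complex and reduced. We fix a smooth $B$-variety $A$ containing $X$ as a closed $B$-stable subvariety. If $X$ is normal and quasi-projective, then $A$ can be taken open in a projective space, by Sumihiro's theorem \cite{Su}.

A torus acts on functions by $(\tau f)(x)=f(\tau^{-1}x)$, and $e^\mu\in R(T)$ is the class of the one-dimensional module of weight $\mu$. For an element $\xi$ of the Lie algebra of a group acting on a smooth variety, $\xi^\sharp$ is the vector field by which $\xi$ acts on functions. Rational characters of $T$ are regarded as linear forms on $\mf{t}=\Lie T$, and on $\mf{b}=\Lie B$ by extending them by zero on $\Lie U$.

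As with multiplier ideals, $\cK_{Z,\lambda}$ can be computed on any desingularization on which $\dv f_\lambda$ has simple normal crossing support, whether equivariant or not. Up to nonequivariant isomorphism, it depends only on $\lambda$ modulo $\Lambda(Z)$. The divisor $\lceil\dv f_\lambda\rceil$ takes finitely many values as $\lambda$ runs over a bounded set. So each $Z$ gives only finitely many classes $[\cK_{Z,\lambda}]$ in $K_0(X)$.

Let $\bb{D}$ be the involution of $K_0^T(X)$ induced by $R\mathcal{H}om_A(-,\omega_A[\dim A])$. We have
\begin{equation}\label{duality}
\bb{D}(e^\mu a)=e^{-\mu}\,\bb{D}(a),\qquad \bb{D}[\cK_Y]=(-1)^{\dim Y}[\cO_Y],
\end{equation}
the second identity holding for $T$-stable irreducible $Y$ with rational singularities.

We use algebraic mixed Hodge modules with rational coefficients, and right $\cD$-modules. The $\cD$-module underlying $M$ is denoted by $\underline{M}$; its increasing Hodge filtration is $F$ and its weight filtration is $W$. For a smooth irreducible $Y$, the module underlying $\bb{Q}^H_Y[\dim Y]$ is $\omega_Y$, and $F$ jumps at $-\dim Y$.

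\section{Hodge sheaves}\label{hodge}

We begin by listing the results of Saito which we use. An exposition can be found in \cite{Sn}.

\medskip
\noindent{\bf (H1)} (\cite[3.2.6 and \S 5.1]{S1}, \cite[\S 2]{S2}.) The functors $M\mapsto F_p\underline{M}$ are exact, with coherent values. Each $\Gr^W_kM$ is pure, and it is canonically a direct sum of modules with strict support on distinct irreducible subvarieties. If $M$ is supported on a closed subvariety, then the ideal of that subvariety annihilates $\Gr^F\underline{M}$.

\medskip
\noindent{\bf (H2)} (\cite[Theorem 2.14]{S2}, \cite[\S 2]{S3}.) If $f$ is a projective morphism of smooth varieties and $F_{p-1}\underline{M}=0$, then for all $i$,
\[F_{p-1}\underline{H^if_*M}=0\qquad\text{and}\qquad R^if_*F_p\underline{M}\xrightarrow{\ \sim\ }F_p\underline{H^if_*M}.\]

\medskip
\noindent{\bf (H3)} (\cite[\S\S 3.1, 3.2 and 5.1]{S1}, \cite[\S 2]{S2}.) Let $C$ be a smooth curve, $t$ a local coordinate at $o\in C$, and $j:(C\setminus o)\times A\to C\times A$ the inclusion. Let $N=j_*N^\circ$ for a mixed Hodge module $N^\circ$. Let $(V_a)_{a\in\bb{Q}}$ be the increasing $V$-filtration of $\underline{N}$ along $o\times A$, indexed so that $t\partial_t-a$ is nilpotent on $\Gr^V_a$. Near $o\times A$, the function $t$ acts bijectively on $\underline{N}$, we have $V_a\,t=V_{a-1}$, and
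\begin{equation}\label{Fj}
F_p\underline{N}=\sum_{i\geq 0}\big(V_0\underline{N}\cap j_*F_{p-i}\underline{N^\circ}\big)\partial_t^i .
\end{equation}
The nearby cycles $\psi_tN$ form a mixed Hodge module on $A$, with
\[F_{p+1}\underline{\psi_tN}=\bigoplus_{-1\leq a<0}F_p\Gr^V_a\underline{N}.\]
The summands $\Gr_a^V$ are the eigenspaces of the semisimple part of the monodromy, which is an automorphism of $\psi_tN$. The operator $t\partial_t-a$ maps $W_k\Gr^V_a$ into $W_{k-2}\Gr^V_a$. Multiplication by $t$ is an $F$-filtered isomorphism $\Gr^V_0\underline{N}\to\Gr^V_{-1}\underline{N}$.

\medskip
\noindent{\bf (H4)} (\cite[\S 3]{S3}.) Let $M$ be pure with strict support $Z$, given on a smooth dense open subset $Z^\circ$ by a polarizable variation of Hodge structure with flat bundle $\mathcal{H}$. Suppose that $F_{p-1}\underline{M}=0$, and put $k=-p-\dim Z$. Let $\pi:\widetilde{Z}\to Z$ be a desingularization such that $j:Z^\circ\hookrightarrow\widetilde{Z}$ has a simple normal crossing complement. Then
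\[F_p\underline{M}=\pi_*\big(\omega_{\widetilde{Z}}\otimes(\mathcal{H}^{>-1}\cap j_*F^k\mathcal{H})\big),\]
where $\mathcal{H}^{>-1}$ is the Deligne extension whose residues have eigenvalues in $(-1,0]$.

\begin{defn}\label{def:datum} A \emph{Hodge datum} on $X$ is a triple $(M,\ep,p)$, where $M$ is a mixed Hodge module on $A$ supported on $X$, $\ep$ is an idempotent of $\End(M)\otimes_\bb{Q}\bb{C}$, and $p$ is an integer with $F_{p-1}\underline{M}=0$. Its $\cD$-module is $\cM:=\ep\underline{M}$, and its \emph{Hodge sheaf} is
\[\cS:=F_p\cM .\]
By (H1), $\cS$ is a coherent $\cO_X$-module, possibly zero. The datum is called \emph{pure} if $M$ is pure with strict support on an irreducible subvariety.

Let $\gamma$ be a rational character of $T$. A \emph{$T$-structure of exponent $\gamma$} on the datum is a $T$-linearization of the quasi-coherent sheaf $\cM$, which is compatible with the action of $T$ on $\cD_A$, preserves $\cS$, and has differential
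\begin{equation}\label{exponent}
\xi\cdot m=-m\,\xi^\sharp+\gamma(\xi)\,m\qquad\text{for }\xi\in\mf{t}.
\end{equation}
It gives a class $[\cS]\in K_0^T(X)$. For a closed subgroup $U'\subset U$, we call the datum \emph{$U'$-equivariant} if $\cM$ is a $U'$-equivariant $\cD$-module in the usual strong sense, that is, if the action $\eta\cdot m=-m\,\eta^\sharp$ of $\Lie U'$ integrates to $U'$.
\end{defn}

We shall usually name a datum by its Hodge sheaf. Exponent zero corresponds to $T$-equivariance of $\cM$ in the usual sense.

\begin{example}\label{ex:hodge} (a) Let $f:Y'\to X$ be a projective morphism from a smooth irreducible variety of dimension $d$, and let $D\subset Y'$ be a simple normal crossing divisor with complement $j$. The lowest piece of $j_*\bb{Q}^H[d]$ is $F_{-d}=\omega_{Y'}(D)$. Hence $R^if_*\omega_{Y'}(D)$ is a Hodge sheaf for every $i$, by (H2). If $f$ is $T$-equivariant and $D$ is $T$-stable, it has a $T$-structure of exponent $0$ inducing its natural linearization. In particular, this applies to $\cK_Y$.

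(b) The sheaf $\cK_{Z,\lambda}$ is a Hodge sheaf. Indeed, choose $m>0$ with $m\lambda\in\Lambda(Z)$, and push the constant variation forward from the \'etale cover $z^m=f_{m\lambda}$ of the open orbit. Let $M$ be the resulting pure module with strict support $Z$, let $\ep$ be the projector onto the flat line bundle generated by $z$, and take $p=-\dim Z$. The Deligne extension of this line bundle is $\cO(\lceil\dv f_\lambda\rceil)\,z$, so the claim follows from (H4).
\end{example}

The variety $A$ is covered by $T$-stable affine open subsets \cite{Su}, and the sections of a $T$-linearized quasi-coherent sheaf over such a subset form a rational $T$-module. Therefore \emph{a $\mf{t}$-stable quasi-coherent subsheaf is $T$-stable}. By \eqref{exponent}, every $\cD$-submodule of $\cM$ is then $T$-stable. Likewise, subquotients of a $U'$-equivariant $\cD$-module are $U'$-equivariant, since $U'$ is connected.

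\begin{lemma}\label{lem:pure} Let $\cS$ be a $U'$-equivariant Hodge sheaf with a $T$-structure of exponent $\gamma$. Then $[\cS]\in K_0^T(X)$ is a finite sum of classes of pure Hodge sheaves with the same two properties.
\end{lemma}
\begin{proof} The idempotent $\ep$ respects the weight filtration of $M$ and the decomposition of $\Gr^WM$ by strict support. The resulting subquotients of $\cM$ inherit both structures, by the preceding remarks. By (H1), their Hodge sheaves are the successive quotients of a finite $T$-stable filtration of $\cS$.
\end{proof}

\section{Identification of the Hodge sheaves on an orbit closure}

\begin{lemma}\label{lem:flat} Let $O$ be a $B$-orbit with closure $Z$, and let $\gamma$ be a rational character of $T$. Let $(\cV,\nabla)$ be a flat bundle on $O$ with a $B$-linearization whose differential is $\xi\cdot v=\nabla_{\xi^\sharp}v+\gamma(\xi)v$. Then $\cV$ has a frame of $B$-eigensections $v_i$. If $\mu_i$ is the weight of $v_i$, then $\lambda_i:=\mu_i-\gamma$ lies in $\Lambda(Z)_\bb{Q}$, and $\nabla v_i=d\log f_{\lambda_i}\otimes v_i$.
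\end{lemma}
\begin{proof} Fix $x\in O$, with stabilizer $B_x$. For $\xi\in\Lie B_x$ the vector field $\xi^\sharp$ vanishes at $x$, so $\xi$ acts on the fiber $\cV_x$ by the scalar $\gamma(\xi)$. In particular, the connected group $U\cap B_x$ acts trivially on $\cV_x$. The quotient $B_x/(U\cap B_x)$ is a closed subgroup of $T$. Hence $\cV_x$ is a sum of characters of $B_x$, each of which extends to a character $\mu_i$ of $B$. This gives the frame $v_i$.

The linear form $\lambda_i=\mu_i-\gamma$ vanishes on $\Lie B_x$. So a positive multiple of it is a character of $B$ trivial on $B_x$, that is, an element of $\Lambda(Z)$. Finally, $\nabla_{\xi^\sharp}v_i=\lambda_i(\xi)v_i$ for all $\xi\in\mf{b}$, and the fields $\xi^\sharp$ span the tangent bundle of $O$.
\end{proof}

\begin{proposition}\label{prop:orbit} Let $\cS\neq 0$ be a pure, $U$-equivariant Hodge sheaf with a $T$-structure of exponent $\gamma$. Then $\cS$ is a torsion-free sheaf on a $B$-stable irreducible subvariety $Z$. If $Z$ has a dense $B$-orbit, then there is a $T$-equivariant isomorphism
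\[\cS\simeq\bigoplus_i e^{\mu_i}\otimes\cK_{Z,\lambda_i},\qquad\text{with }\ \mu_i-\lambda_i=\gamma\ \text{ for all }i.\]
\end{proposition}
\begin{proof} Let $Z$ be the strict support of $M$. It is also the support of the nonzero summand $\cM$, so it is stable under $T$ and $U$. The sheaf $\cS$ is torsion-free on $Z$ by (H4).

Let $O\subset Z$ be a dense orbit. By Kashiwara's theorem, the restriction of $\cM$ to $A\setminus(Z\setminus O)$ is the direct image of $\omega_O\otimes\cV$, for a holonomic left $\cD_O$-module $\cV$. Here $\omega_O\otimes\cV$ is the subsheaf annihilated by the ideal of $O$, so it inherits the actions of $T$ and $U$. The module $\cV$ is a flat bundle on a dense open subset, and it is isomorphic to all its translates. Hence it is a flat bundle on all of $O$. An action of $U$ is determined by its differential, so the two actions combine to a $B$-linearization as in Lemma \ref{lem:flat}. By that lemma, $\cV$ has finite monodromy.

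Take $Z^\circ\subset O$, $\mathcal{H}$ and $k$ as in (H4), so that $\cV|_{Z^\circ}=\ep\mathcal{H}$. On a finite \'etale cover of $Z^\circ$, the bundle $\cV$ is contained in the monodromy invariant part of $\mathcal{H}$. That part is a constant variation of Hodge structure, by the theorem of the fixed part \cite[Theorem 7.22]{Sch}. Therefore $\cV':=\ep F^k\mathcal{H}$ is a flat subbundle of $\cV|_{Z^\circ}$. It extends to a flat subbundle of $\cV$ on $O$, because $\pi_1(Z^\circ)\to\pi_1(O)$ is surjective. Being flat, it is $B$-stable.

Apply Lemma \ref{lem:flat} to $\cV'$, obtaining a frame $v_i$. The Deligne extension is an exact functor, so
\[\ep\big(\mathcal{H}^{>-1}\cap j_*F^k\mathcal{H}\big)=(\cV')^{>-1}=\bigoplus_i\cO_{\widetilde{Z}}(\lceil\dv f_{\lambda_i}\rceil)\,v_i.\]
Now (H4) gives $\cS=\bigoplus_i\cK_{Z,\lambda_i}\otimes v_i$. The linearization of a torsion-free sheaf is determined by the action on its rational sections, and $v_i$ has weight $\mu_i$. This completes the proof.
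\end{proof}

\section{Statement of Main Results}

In the next theorem the action of $B$ on $X$ is arbitrary. Parts (A) and (B) are proved in Sections \ref{sec:A} and \ref{sec:B}.

\begin{theorem}\label{main} Let $\cS$ be a Hodge sheaf on $X$.
\begin{enumerate}
\item[(A)] If $\cS$ has a $T$-structure of exponent $\gamma$, then there is a finite expansion
\[[\cS]=\sum_k x_{J_k}[\cS_k]\qquad\text{in }K_0^T(X),\]
where $J_k\subset\{1,\dots,n\}$, and $\cS_k$ is a pure, $U$-equivariant Hodge sheaf with a $T$-structure whose exponent lies in $\gamma+\Pi_{J_k}$.
\item[(B)] In general, $[\cS]\in K_0(X)$ is a finite sum of classes of pure, $U$-equivariant Hodge sheaves which admit $T$-structures.
\end{enumerate}
\end{theorem}

By Proposition \ref{prop:orbit}, each nonzero sheaf on the right is torsion-free on a $B$-stable irreducible subvariety. We first deduce the results of the Introduction.

\begin{proof}[Proof of Theorem \ref{thm:sph}] By Example \ref{ex:hodge}(a), $\cK_Y$ is a Hodge sheaf, of exponent $0$ if $Y$ is $T$-stable. Every $B$-stable irreducible subvariety of $X$ has a dense orbit. Apply Theorem \ref{main}, and then apply Proposition \ref{prop:orbit} to each term.
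\end{proof}

The same proof works with $\cK_Y$ replaced by any of the sheaves $R^if_*\omega_{Y'}(D)$ of Example \ref{ex:hodge}(a).

\begin{proof}[Proof of Theorem \ref{thm:sign}] The connected group $T$ permutes the finitely many $U$-orbits, so these are also the $B$-orbits. A $B$-eigenfunction on such an orbit is $U$-invariant and hence constant. Thus $\Lambda(Z)=0$ for all $Z$. By Theorem \ref{thm:sph}(a),
\[[\cK_Y]=\sum_Z c_Z[\cK_Z],\]
where each $c_Z$ is a finite sum of terms $x_Je^\mu$, with $\mu$ a character lying in $\Pi_J$. Such a $\mu$ has nonnegative integral coordinates in the basis $\alpha_1,\dots,\alpha_r$, and so does each $\beta_j$. Hence $c_Z\in\bb{Z}_{\geq 0}[(e^{\alpha_1}-1),\dots,(e^{\alpha_r}-1)]$. Now apply $\bb{D}$ and use \eqref{duality}.
\end{proof}

\begin{example} The factors $e^\mu$ in Theorem \ref{thm:sph} cannot be omitted. Let $T=\bb{G}_m$, with basic character $\alpha$, act on $X=\bb{A}^2$ with weights $\beta_1=2\alpha$ and $\beta_2=3\alpha$. Let $U=\bb{A}^2$ act by translations, and let $Y$ be the cuspidal cubic $z_1^3=z_2^2$. Comparing the characters of the spaces of sections gives
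\[[\cK_Y]=\frac{(e^{2\alpha}-1)(e^{3\alpha}-1)}{e^{\alpha}-1}\,[\omega_X]=(e^{\beta_2}-1)(1+e^{\beta_1/2})\,[\omega_X].\]
The coefficient has the predicted form, but it is not a polynomial in $e^{\beta_1}$ and $e^{\beta_2}$.
\end{example}

Now let $G$ be the Kac-Moody group of an arbitrary generalized Cartan matrix, with adjoint torus $T$ and simple roots $\alpha_1,\dots,\alpha_r$. Let $P$ be any standard parabolic subgroup, $W^P$ the set of minimal coset representatives, and $X_w^P$ the Schubert variety of $w\in W^P$, which has dimension $l(w)$. The classes $[\cO_{X_u^P\times X_v^P}]$ with $u,v\leq w$ form an $R(T)$-basis of $K_0^T(X_w^P\times X_w^P)$ (cf. \cite[\S 5.5]{CG}). With $\Delta$ the diagonal map, write
\[\Delta_*[\cO_{X_w^P}]=\sum_{u,v}d_{u,v}^w(P)\,[\cO_{X_u^P\times X_v^P}].\]
The $d_{u,v}^w(P)$ are the structure constants of the product in the basis dual to the Schubert structure sheaves. For $G$ symmetrizable and $P$ of finite type, they are the constants studied in \cite{CK}, by \cite[Proposition 3.9]{CK}.

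\begin{corollary}\label{cor:KM} For all $G$, $P$ and $u,v,w\in W^P$, the element $(-1)^{l(w)-l(u)-l(v)}d_{u,v}^w(P)$ lies in $\bb{Z}_{\geq 0}[(e^{-\alpha_1}-1),\dots,(e^{-\alpha_r}-1)]$.
\end{corollary}
\begin{proof} Schubert varieties are normal and projective with rational singularities \cite[Theorem 8.2.2]{K}, and so are their products. The unipotent radical of the Borel subgroup of $G$ acts on $X_w^P$ through a finite-dimensional $T$-stable quotient $\bar{U}$. The weights of $\bar U$ are positive roots, and its orbits are the Schubert cells. Apply Theorem \ref{thm:sign} to $X=X_w^P\times X_w^P$, the group $T\ltimes(\bar{U}\times\bar{U})$, and $Y=\Delta(X_w^P)$.
\end{proof}

For a general spherical variety the classes $[\cK_{Z,\lambda}]$ are not a basis, but the multiplicative statement survives in the following form. Here $K^0(X)$ is the Grothendieck ring of vector bundles.

\begin{corollary}\label{cor:ring} Let $X$ be projective with finitely many $B$-orbits. For $a\in K^0(X)$, the following are equivalent:
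\begin{enumerate}
\item[(i)] $\chi(X,a\cdot[\cK_{Z,\lambda}])\geq 0$ for each of the finitely many classes $[\cK_{Z,\lambda}]$;
\item[(ii)] $\chi(X,a\cdot[\cS])\geq 0$ for every Hodge sheaf $\cS$ on $X$.
\end{enumerate}
The set of such $a$ is closed under addition and multiplication.
\end{corollary}
\begin{proof} The equivalence follows from Theorem \ref{main}(B), Proposition \ref{prop:orbit} and Example \ref{ex:hodge}(b). Suppose that $a$ and $b$ satisfy (i), and let $\cS$ be a Hodge sheaf. By (H2), $\Delta_*\cS$ is a Hodge sheaf on $X\times X$, on which $B\times B$ has finitely many orbits. Thus $[\Delta_*\cS]$ is a finite sum of classes of sheaves
\[\cK_{Z\times Z',(\lambda,\lambda')}=\cK_{Z,\lambda}\boxtimes\cK_{Z',\lambda'}.\]
Hence $\chi(ab\cdot[\cS])=\chi((a\boxtimes b)\cdot[\Delta_*\cS])$ is a sum of products $\chi(a\cdot[\cK_{Z,\lambda}])\,\chi(b\cdot[\cK_{Z',\lambda'}])$, all of which are nonnegative.
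\end{proof}

\section{Study of the limit of a family of Hodge sheaves}

Let $C$ be $\bb{A}^1$ or $\bb{P}^1$, with an action of $T$ fixing a point $o$. Let $t$ be a coordinate at $o$ which is a $T$-eigenfunction, of weight $\beta$. Let $T$ act diagonally on $C\times A$, and let $j:(C\setminus o)\times A\to C\times A$ be the inclusion.

Let $(N^\circ,\ep,q)$ be a Hodge datum on $(C\setminus o)\times X$, with $\cD$-module $\cN^\circ$ and a $T$-structure of exponent $\gamma$. Since $j$ is an affine open embedding, $N:=j_*N^\circ$ is a mixed Hodge module. Put
\[\cN:=\ep\underline{N}=j_*\cN^\circ,\qquad \cE:=F_q\cN .\]

\begin{proposition}\label{prop:limit} With this notation:
\begin{enumerate}
\item[(a)] $(N,\ep,q)$ is a Hodge datum on $C\times X$ with a $T$-structure of exponent $\gamma$, and $t$ acts injectively on $\cE$ near $o\times X$.
\item[(b)] The class of $\cE_o:=\cE/\cE t$ in $K_0^T(X)$ is a finite sum of classes of Hodge sheaves $\cS_k$, with $T$-structures of exponents $\gamma+c_k\beta$, where $c_k\in\bb{Q}$ and $0\leq c_k<1$.
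\item[(c)] Suppose that a closed subgroup $U'\subset U$ acts on $C$ fixing $o$, and that $\cN^\circ$ is equivariant for its diagonal action. Then the $\cS_k$ are $U'$-equivariant.
\end{enumerate}
\end{proposition}
\begin{proof} (a) By \eqref{Fj}, we have $F_{q-1}\underline{N}=0$ and, near $o\times A$,
\begin{equation}\label{lowest}
\cE=V_0\cN\cap j_*F_q\cN^\circ .
\end{equation}
The linearization of $\cN^\circ$ extends to $j_*\cN^\circ$, and it still satisfies \eqref{exponent}. The $V$-filtration is unique, hence $T$-stable. So $\cE$ is $T$-stable. The function $t$ acts injectively on all of $\cN$.

(b) By \eqref{lowest} and the equality $V_0\,t=V_{-1}$, we have $\cE\cap V_{-1}\cN=\cE t$. Therefore the $V$-filtration induces a finite $T$-stable filtration of $\cE_o$, and
\begin{equation}\label{Vsum}
[\cE_o]=\sum_{-1<a\leq 0}[F_q\Gr^V_a\cN].
\end{equation}
By (H3), each $\Gr^V_a\cN$ in this sum is the $\cD$-module of a Hodge datum $(\psi_tN,\ep_a,q+1)$ on $X$, with Hodge sheaf $F_q\Gr_a^V\cN$. Here $\ep_a$ is the product of $\psi_t(\ep)$ with an eigenprojector of the semisimple monodromy. For $a=0$, we transport the Hodge module structure from $\Gr^V_{-1}$ by means of $t$, which intertwines $t\partial_t$ with $t\partial_t+1$; we keep the linearization that $\Gr^V_0\cN$ inherits from $\cN$.

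For $\xi\in\mf{t}$, the vector field $\xi^\sharp$ on $C\times A$ is $\beta(\xi)\,t\partial_t+\xi_A^\sharp$, where $\xi_A^\sharp$ is the vector field on $A$. So \eqref{exponent} gives, for a section $m$ of $\Gr^V_a\cN$,
\begin{equation}\label{defect}
\xi\cdot m=-m\,\xi_A^\sharp+(\gamma-a\beta)(\xi)\,m-\beta(\xi)\,m\,(t\partial_t-a).
\end{equation}
Each $W_k\Gr^V_a\cN$ is a $\cD_A$-submodule, which $t\partial_t-a$ maps into $W_{k-2}\Gr^V_a\cN$. By \eqref{defect} it is $\mf{t}$-stable, hence $T$-stable. On $\Gr^W_k\Gr^V_a\cN$ the last term of \eqref{defect} vanishes. Thus the datum $(\Gr^W_k\psi_tN,\ep_a,q+1)$ has a $T$-structure of exponent $\gamma-a\beta$. Since $0\leq -a<1$, part (b) follows from \eqref{Vsum} and the exactness of $F_{q+1}$.

(c) The module $\cN$ is $U'$-equivariant. The group $U'$ preserves the divisor $o\times A$, and hence the $V$-filtration. Being unipotent, it acts trivially on the tangent line to $C$ at $o$. So, for $\eta\in\Lie U'$, the $C$-component of $\eta^\sharp$ is a regular multiple of $t^2\partial_t$, which maps $V_a$ into $V_{a-1}$. Consequently, the induced action of $U'$ on $\Gr^V_a\cN$ has differential $\eta\cdot m=-m\,\eta_A^\sharp$. This says that $\Gr^V_a\cN$ is a $U'$-equivariant $\cD_A$-module, and the same follows for its subquotients.
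\end{proof}

\section{Proof of part (A) of Theorem \ref{main}}\label{sec:A}

Choose a complete flag of $B$-stable subspaces in $\Lie U$, and a basis of $T$-eigenvectors adapted to it. After renumbering the $\beta_i$, this gives normal subgroups
\[1=U_0\subset U_1\subset\cdots\subset U_n=U\]
of $B$, and homomorphisms $u_i:\bb{G}_a\to U$, such that $U_i=U_{i-1}\rtimes u_i(\bb{G}_a)$ and $\tau u_i(s)\tau^{-1}=u_i(\beta_i(\tau)s)$ for $\tau\in T$.

\begin{proposition}\label{prop:step} Let $\cS$ be a $U_{i-1}$-equivariant Hodge sheaf with a $T$-structure of exponent $\gamma$. Then
\[[\cS]=(e^{\beta_i}-1)[\cS']+\sum_k[\cS_k]\qquad\text{in }K_0^T(X),\]
where $\cS'$ and the finitely many $\cS_k$ are $U_i$-equivariant Hodge sheaves with $T$-structures. The exponent of $\cS'$ is $\gamma$, and that of $\cS_k$ is $\gamma+c_k\beta_i$, with $c_k\in\bb{Q}$ and $0\leq c_k<1$.
\end{proposition}
\begin{proof} Write $\beta=\beta_i$ and $u=u_i$, and let $(M,\ep,p)$ be the datum of $\cS$. Let $\sigma:U_i\to U_i/U_{i-1}=\bb{G}_a$ be the projection. Let $T$ act on $\bb{A}^1$ by $s\mapsto\beta(\tau)s$, and let $U_i$ act by $s\mapsto s+\sigma(g)$. Both actions extend to $\bb{P}^1$ and fix $\infty$. The function $s$ has weight $-\beta$, and the coordinate $t=1/s$ at $\infty$ has weight $\beta$.

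\smallskip
\emph{The family.} The automorphism $\phi(s,x)=(s,u(s)x)$ of $\bb{A}^1\times A$ commutes with the diagonal action of $T$. Put
\[N^\circ:=\phi_*\big(\bb{Q}^H_{\bb{A}^1}[1]\boxtimes M\big),\qquad q:=p-1.\]
Then $(N^\circ,\ep,q)$ is a Hodge datum on $\bb{A}^1\times X$. Its $\cD$-module is $\cN^\circ=\phi_*(\omega_{\bb{A}^1}\boxtimes\cM)$, its Hodge sheaf is $\phi_*(\omega_{\bb{A}^1}\boxtimes\cS)$, and it has a $T$-structure of exponent $\gamma$. The map $[g,x]\mapsto(\sigma(g),gx)$ is a $U_i$-equivariant isomorphism
\[U_i\times^{U_{i-1}}A\xrightarrow{\ \sim\ }\bb{A}^1\times A,\]
under which $\cN^\circ$ is the module induced from the $U_{i-1}$-equivariant module $\cM$. Hence $\cN^\circ$ is equivariant for the diagonal action of $U_i$.

Apply Proposition \ref{prop:limit} with $C=\bb{P}^1$ and $o=\infty$. We obtain a Hodge datum $(N,\ep,q)$ on $\bb{P}^1\times X$, whose Hodge sheaf $\cE$ satisfies
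\begin{equation}\label{atinfty}
[\cE_\infty]=\sum_k[\cS_k],
\end{equation}
with the $\cS_k$ as in the statement.

\smallskip
\emph{The sweep.} Let $\rho:\bb{P}^1\times A\to A$ be the projection, and let $\rho^\circ$ be its restriction to $\bb{A}^1\times A$. Since $\cN=j_*\cN^\circ$ and $\rho^\circ$ is affine, the $\cD$-module direct image of $\cN$ under $\rho$ is the complex
\[\rho^\circ_*\cN^\circ\xrightarrow{\ \cdot\,\partial_s\ }\rho^\circ_*\cN^\circ\]
in degrees $-1$ and $0$. It has no cohomology in degree $1$. By (H2), therefore,
\begin{equation}\label{vanish}
R^1\rho_*\cE=0,
\end{equation}
and $\cS':=\rho_*\cE$ is the Hodge sheaf of the datum $(H^0\rho_*N,\ep,q)$. The $\cD$-module $\cM'$ of this datum is the cokernel of $\partial_s$. It is $U_i$-equivariant, as the direct image of an equivariant module under an equivariant map.

The action of $T$ descends to $\cM'$, and the injection $\rho_*\cE\to\cM'$ is $T$-equivariant. For $\xi\in\mf{t}$ we have $\xi^\sharp=\xi_A^\sharp-\beta(\xi)\,s\partial_s$, and $(ms)\partial_s$ is zero in the cokernel. So this $T$-structure has exponent $\gamma$.

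\smallskip
\emph{The identity.} Let $I_0$ and $I_\infty$ be the ideal sheaves of $0$ and $\infty$ in $\bb{P}^1$. Multiplication by $s$ is an isomorphism $I_\infty\to I_0$ which shifts weights by $-\beta$, so $[I_0]=e^{-\beta}[I_\infty]$. The local equations $s$ and $t$ of the two fibers act injectively on $\cE$. The fiber of $\cE$ over $0$ is $ds\otimes\cS$, which has class $e^{-\beta}[\cS]$.

Put $b:=[R\rho_*(\cE\otimes I_\infty)]\in K_0^T(X)$. Push forward the exact sequences
\[0\to\cE\otimes I_0\to\cE\to\cE_0\to 0,\qquad 0\to\cE\otimes I_\infty\to\cE\to\cE_\infty\to 0.\]
In view of \eqref{vanish}, this gives
\[e^{-\beta}[\cS]=[\cS']-e^{-\beta}\,b,\qquad [\cE_\infty]=[\cS']-b.\]
Eliminating $b$, we get $[\cS]=(e^\beta-1)[\cS']+[\cE_\infty]$. Together with \eqref{atinfty}, this is the required expansion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(A)] We claim that, for $0\leq i\leq n$, the class $[\cS]$ is a finite sum of terms $x_J[\cS'']$ of the following kind: $J\subset\{1,\dots,i\}$, and $\cS''$ is a $U_i$-equivariant Hodge sheaf with a $T$-structure of exponent
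\[\gamma+\sum_{j\leq i,\ j\notin J}c_j\beta_j,\qquad c_j\in\bb{Q},\quad 0\leq c_j<1.\]
For $i=0$ there is nothing to prove. To pass from $i-1$ to $i$, apply Proposition \ref{prop:step} to each term. The case $i=n$, followed by Lemma \ref{lem:pure}, gives part (A).
\end{proof}

\section{Proof of part (B) of Theorem \ref{main}}\label{sec:B}

Definition \ref{def:datum} and Proposition \ref{prop:limit} apply equally well to any subtorus of $T$.

\begin{lemma}\label{lem:torus} Let $T_1=T_0\times\bb{G}_m$ be a subtorus of $T$, and let $\cS$ be a Hodge sheaf with a $T_0$-structure. Then $[\cS]\in K_0(X)$ is a finite sum of classes of Hodge sheaves with $T_1$-structures.
\end{lemma}
\begin{proof} Let $(M,\ep,p)$ be the datum of $\cS$, and let $\gamma$ be its exponent. Let $T_1$ act on $\bb{A}^1$ by multiplication through its factor $\bb{G}_m$. Let $\phi(t,x)=(t,t\cdot x)$ on $\bb{G}_m\times A$, and put
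\[N^\circ:=\phi_*\big(\bb{Q}^H_{\bb{G}_m}[1]\boxtimes M\big).\]
The map $\phi$ commutes with $T_0$, and it carries the action of $\bb{G}_m$ on the first factor to the diagonal action. Hence the datum $(N^\circ,\ep,p-1)$ has a $T_1$-structure of exponent $(\gamma,0)$.

Proposition \ref{prop:limit}, with $C=\bb{A}^1$ and $o=0$, gives a coherent sheaf $\cE$ on $\bb{A}^1\times X$ such that $[\cE_0]$ is a finite sum of classes of Hodge sheaves with $T_1$-structures. The fiber of $\cE$ over $1$ is $\cS$, and both $t$ and $t-1$ act injectively on $\cE$. The pull-back $K_0(X)\to K_0(\bb{A}^1\times X)$ is an isomorphism, and the derived restriction to any fiber is its inverse (cf. \cite[Theorem 5.4.17]{CG}). Therefore $[\cS]=[\cE_0]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(B)] Write $T$ as a product of copies of $\bb{G}_m$. Starting from the trivial torus and applying Lemma \ref{lem:torus} once for each factor, we reduce to the case in which $\cS$ has a $T$-structure. Now apply part (A) and forget the action of $T$. The terms with $J_k\neq\emptyset$ become zero, and the remaining terms have coefficient $1$.
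\end{proof}

\section{Appendix}

Here we spell out Theorem \ref{thm:sph}(b) for $B=T$. Let $X$ be a normal projective toric variety with character lattice $\Lambda$. An ample $T$-linearized line bundle $L$ on $X$ has a lattice polytope $Q(L)\subset\Lambda_\bb{R}$, and each orbit closure $Z$ corresponds to a face of it. We denote the relative interior of this face by $Q_Z^\circ(L)$.

\begin{theorem} Let $Y\subset X$ be an irreducible closed subvariety, with a desingularization $\pi:\widetilde{Y}\to Y$. There is a finite list of pairs $(Z_k,\lambda_k)$, where $Z_k$ is an orbit closure and $\lambda_k\in\Lambda(Z_k)_\bb{Q}$, such that for every ample $L$,
\[\dim H^0(\widetilde{Y},\omega_{\widetilde{Y}}\otimes\pi^*L)=\sum_k\#\big(Q_{Z_k}^\circ(L)\cap(\Lambda+\lambda_k)\big).\]
\end{theorem}
\begin{proof} By Theorem \ref{thm:sph}(b), we have $[\cK_Y]=\sum_k[\cK_{Z_k,\lambda_k}]$ in $K_0(X)$. Multiply by $L$ and take Euler characteristics. By the relative and the absolute Kawamata-Viehweg vanishing theorems, each of these is the dimension of the space of sections of the corresponding line bundle on a desingularization.

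It remains to count sections on the right. Drop the index $k$, and take $\widetilde{Z}$ to be toric. After changing the sign of $\lambda$ if necessary, the coefficient of $\dv f_\lambda$ along the divisor $D_\nu$ of a primitive ray generator $\nu$ is $\langle\lambda,\nu\rangle$. Write the pull-back of $L$ as $\cO(\sum_\nu a_\nu D_\nu)$. Up to a lattice translation, the face corresponding to $Z$ is the full-dimensional polytope in $\Lambda(Z)_\bb{R}$ defined by $\langle m,\nu\rangle\geq-a_\nu$ for all $\nu$. The sections of $\omega_{\widetilde{Z}}(\lceil\dv f_\lambda\rceil)\otimes L$ have a basis indexed by those $m\in\Lambda(Z)$ for which
\[\langle m,\nu\rangle+a_\nu-1+\lceil\langle\lambda,\nu\rangle\rceil\geq 0\qquad\text{for all }\nu.\]
This condition is equivalent to $\langle m+\lambda,\nu\rangle>-a_\nu$ for all $\nu$, which says that $m+\lambda$ lies in the interior of the face.
\end{proof}

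\end{document}
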